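\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathop{\mathsf{E}}\nolimits}
\renewcommand{\Pr}{\mathop{\mathsf{Pr}}\nolimits}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\dist}{\bar\rho}

\begin{document}

\title{Scheduling Arbitrary Dags under Uncertainty:\\ Polylogarithmic Upper and Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A directed acyclic graph of $t$ tasks is to be executed by $n$ unreliable workers, where an attempt of worker $i$ at task $x$ succeeds with probability $p_{i,x}$. The objective is the expected completion time. Malewicz solved this problem in polynomial time when both the width of the dag and the number of workers are bounded. Polylogarithmic approximations were later found for forests, but none was known for general dags, even without failures.

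We give a randomized polynomial time $O(\log^2 t\,\log(t+n))$-approximation for every dag and any number of workers. We also show that, for every $\varepsilon>0$, the factor $(\log t)^{2-\varepsilon}$ cannot be achieved unless NP has quasi-polynomial time algorithms. The lower bound holds even when each task has a single capable worker who never fails, and it improves a recent $(\log t)^{\gamma}$ bound, for some constant $\gamma>0$, of Guruswami, Ren and Tang. For that special case, our algorithm refutes the polynomial hardness conjectured by Davies et al., unless $\mathrm{NP}\subseteq\mathrm{BPP}$.
\end{abstract}

\section{Introduction}

When a large computation runs on shared machines, a task handed to a machine may come back undone, and everything that depends on it has to wait. A scheduler can protect an urgent task by giving it to several machines at once, but those machines are then lost to other tasks. The manager of a project faces the same choice when staffing its activities.

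Malewicz~\cite{Mal07} captured this choice in the problem called ROPAS. A directed acyclic graph (dag) describes $t$ tasks, and there are $n$ workers. In every round each worker may attempt one task whose parents have all been executed. Worker $i$ succeeds at task $x$ with probability $p_{i,x}$, and the expected number of rounds is to be minimized. Malewicz gave an exact polynomial time algorithm for dags of constant width with a constant number of workers. He proved that lifting either restriction makes the problem NP-hard, and that after lifting both it cannot be approximated within a factor below $5/4$. This paper asks how well the unrestricted problem can be approximated.

\subsection{Contributions}

We show that the best achievable factor is polylogarithmic.

\begin{itemize}
\item[(i)] We give a randomized polynomial time $O(\log^2 t\,\log(t+n))$-approximation for ROPAS, with no assumption on the dag, the workers or the probabilities (Theorem~\ref{t.alg}). A linear program assigns a nominal time to each task and a distance to each pair of tasks. Nominal times grow along an arc by at least the distance between its ends. Hence they can be perturbed by any Lipschitz function without violating a dependency. We construct a random Lipschitz function that spreads out the work of all workers at once.

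\item[(ii)] We prove that for every $\varepsilon>0$ there is no polynomial time $(\log t)^{2-\varepsilon}$-approximation, unless NP has quasi-polynomial time algorithms (Theorem~\ref{t.hard}). The reduction is deterministic.
\end{itemize}

The instances in (ii) are {\em unit instances}: each task has one worker with success probability $1$, and all other workers have success probability $0$. This special case is known as unit-length Unique-Machine Precedence Scheduling (UMPS).

\begin{itemize}
\item[(iii)] Unit-length UMPS has a randomized $O(\log^3t)$-approximation (Corollary~\ref{c.umps}). So Conjecture~2 of Davies et al.~\cite{DKRSTZ22}, which says that some factor $t^{\varepsilon}$ is NP-hard for this problem, is false unless $\mathrm{NP}\subseteq\mathrm{BPP}$.
\end{itemize}

The two bounds do not meet. For $n$ polynomial in $t$ they place the optimal exponent of $\log t$ between $2$ and $3$, and we leave its exact value open.

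\subsection{Related work}

Lin and Rajaraman~\cite{LR07} gave the first approximation algorithms for ROPAS. They cover independent tasks, disjoint chains and directed forests. Crutchfield, Dzunic, Fineman, Karger and Scott~\cite{CDFKS08} improved the three factors to $O(\ell)$, $O(\ell\log(t+n))$ and $O(\ell\log t\log(t+n))$, where $\ell=\log\log\min\set{t,n}$. On those classes their bounds remain better than ours. As in both papers, we measure progress on a task by the probability mass spent on it. Deterministic forests on unrelated machines were treated in~\cite{KMPS09}. These algorithms for chains and forests use the random delays of~\cite{LMR94,SSW94}, which shift each chain rigidly.

For general dags the question was open already for UMPS, which was introduced by Davies, Kulkarni, Rothvoss, Sandeep, Tarnawski and Zhang~\cite{DKRSTZ22}. Guruswami, Ren and Tang~\cite{GRT26} report that no nontrivial approximation was known for it. They prove that every constant factor is NP-hard for unit-length UMPS, and that $(\log t)^\gamma$ is hard for some constant $\gamma>0$ unless NP has quasi-polynomial time algorithms. As far as we know, this was also the best lower bound for ROPAS. Our lower bound uses the same assumption.

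Our algorithm borrows from the theory of metric embeddings. The relaxation is a spreading metric in the sense of~\cite{ENRS00}. Feige's bandwidth algorithm~\cite{Fei00} is the source of two ideas: mapping a metric to the line at random, and bounding the probability of a $k$-fold collision by a product over the edges of a tree. Charging each scale to the local growth of balls, so that the charges telescope, comes from~\cite{FRT04,KLMN05}. Exponentially distributed shifts of cluster centers appear in~\cite{LS93,Bar96,MPX13}.

Our lower bound composes a constant gap with itself along a tree of polylogarithmic height. In this respect it follows the $\log^{2-\varepsilon}$ bound of Halperin and Krauthgamer for group Steiner trees~\cite{HK03}. Colors encode time offsets, and cyclic shifts of a coloring are used, as in~\cite{GRT26}. We keep the reduction small and deterministic with the expander techniques of~\cite{AKS87,INW94}.

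\subsection{Paper organization}

Section~\ref{s.def} fixes the model. Section~\ref{s.alg} develops the algorithm. Section~\ref{s.hard}, which can be read independently of Section~\ref{s.alg}, proves the lower bound.

\section{Model and background}
\label{s.def}

We write $[t]=\set{1,\ldots,t}$ and $u_+=\max\set{u,0}$. Tasks are the nodes $[t]$ of a dag, with $t\ge2$, and workers are the elements of $[n]$. A task is {\em eligible} if it has not been executed and all its parents have been. In each of the rounds $1,2,\ldots$, every worker either idles or is assigned to an eligible task. Several workers may share a task. Attempts succeed independently, and a task is {\em executed} in the first round in which an attempt at it succeeds. The {\em completion time} is the round in which the last task is executed. A {\em regimen} chooses each assignment as a function of the set of executed tasks.

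\medskip\noindent
{\bf ROPAS}\\
{\it Instance:} A dag on $t$ tasks, $n$ workers, and rational success probabilities $p_{i,x}\in[0,1]$ such that $\max_ip_{i,x}>0$ for every task $x$.\\
{\it Objective:} Minimize the expected completion time.
\medskip

Let $\OPT$ be the minimum over all regimens. Executing the tasks one at a time shows that $1\le\OPT\le\sum_x1/\max_ip_{i,x}$.

The table of a regimen can have exponential size. We therefore follow~\cite{LR07,CDFKS08} and let an algorithm act as a {\em policy}, which computes the assignment of each round and may use the history of the execution. Our policy also tosses coins. A {\em polynomial time $\alpha$-approximation} is a policy that spends polynomial time per round and has expected completion time at most $\alpha\cdot\OPT$.

Fix a regimen with finite expected completion time. Let $N_{i,x}$ be the number of rounds in which worker $i$ is assigned to $x$. Call $M_x=\sum_ip_{i,x}N_{i,x}$ the {\em mass} spent on $x$. It is rarely small.

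\begin{lemma}
\label{l.mass}
For every task $x$ we have $\E[\min\set{1,M_x}]\ge1/2$.
\end{lemma}

\begin{proof}
Let $w_j$ be the sum of $p_{i,x}$ over the workers assigned to $x$ in round $j$. It is determined before the attempts of that round. Given the past, $x$ is executed in round $j$ with probability at most $w_j$. If $M_x\le u$, then $x$ is executed in a round $j$ with $w_1+\dots+w_j\le u$. Therefore
$$
\Pr[M_x\le u]\le\E\Big[\sum_jw_j\cdot\mathbf 1[w_1+\dots+w_j\le u]\Big]\le u~.
$$
Integrating $\Pr[M_x>u]\ge1-u$ over $u\in[0,1]$ gives the claim.
\end{proof}

\section{Scheduling algorithm for the unrestricted problem}
\label{s.alg}

We first solve a linear program and then discard part of its assignment of workers to tasks. Next we draw random delays. Finally we turn the delayed solution into a policy.

\subsection{A linear relaxation}

Let $T\ge1$ be a power of two, which serves as a guess for $\OPT$. Put $r_0=T/2^{\lceil\log_2t\rceil}$, so that $r_0\le T/t$. The set $\cR$ of {\em scales} consists of the numbers $2^j$, with $j$ an integer, that lie in $[r_0/8,2T]$. There are $S=\lceil\log_2t\rceil+5$ scales.

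The program $\mathrm{LP}(T)$ has nonnegative variables $m_x$, $\rho(x,y)=\rho(y,x)$, $a_{i,x}$ and $b_{i,x,c}$. Here $i$ is a worker, and $x,y,c$ are tasks that need not be distinct. Informally, $m_x$ is the nominal time of $x$, and $\rho(x,y)$ is the length of time spanned by $x$ and $y$ together. In particular $d_x:=\rho(x,x)$ is the duration of $x$. The variable $a_{i,x}$ is the work of $i$ on $x$, and $b_{i,x,c}$ is this work weighted by its distance from $c$. The following constraints are imposed for all $i,x,y,c$ and all $r\in\cR$.
\begin{align}
&\max\set{1,r_0}\le d_x\le\rho(x,y)\le2T,\qquad \rho(x,c)\le\rho(x,y)+\rho(y,c), \label{e.metric}\\
&m_x\le3T,\qquad m_y-m_x\ge\rho(x,y)\ \text{ if $x\to y$ is an arc}, \label{e.arc}\\
&\tfrac12\le\sum_ip_{i,x}a_{i,x}\le1,\qquad a_{i,x}\le d_x,\qquad\sum_xa_{i,x}\le T, \label{e.work}\\
&\sum_ip_{i,x}b_{i,x,c}\le\rho(x,c), \label{e.moment}\\
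&\sum_x\big(a_{i,x}-b_{i,x,c}/r\big)_+\le2r. \label{e.spread}
\end{align}
With an auxiliary variable for each positive part, this is a linear program of polynomial size.

\begin{lemma}
\label{l.lp}
If $T\ge\OPT$, then $\mathrm{LP}(T)$ is feasible.
\end{lemma}

\begin{proof}
Run an optimal regimen. Let $F_x$ be the round in which $x$ is executed. Let $G_x$ be the largest $F_y$ over the parents $y$ of $x$, or $0$ if $x$ is a source. All work on $x$ takes place in the rounds of the interval $(G_x,F_x]$. Define
$$
\Delta(x,y)=\max\set{F_x,F_y}-\min\set{G_x,G_y},\qquad A_{i,x}=\frac{N_{i,x}}{\max\set{1,M_x}}~.
$$
Number the tasks in topological order, and set
$$
\rho(x,y)=\E[\Delta(x,y)]+r_0,\quad m_x=\E[F_x+G_x]+x\,r_0,\quad a_{i,x}=\E[A_{i,x}],\quad b_{i,x,c}=\E[A_{i,x}\Delta(x,c)]~.
$$

The number $\Delta(x,y)$ is the length of the shortest interval containing both $(G_x,F_x]$ and $(G_y,F_y]$. So $\Delta$ obeys the triangle inequality and $1\le\Delta(x,x)\le\Delta(x,y)$. Also $\Delta$ never exceeds the completion time. This gives~(\ref{e.metric}). For an arc $x\to y$ we have $F_x\le G_y$, so
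$$
\Delta(x,y)=F_y-G_x\le(F_y+G_y)-(F_x+G_x)~.
$$
Together with $tr_0\le T$, this gives~(\ref{e.arc}).

Since $\sum_ip_{i,x}A_{i,x}=\min\set{1,M_x}$, we obtain~(\ref{e.moment}) and, by Lemma~\ref{l.mass}, the first part of~(\ref{e.work}). The other parts hold because $A_{i,x}\le N_{i,x}\le\Delta(x,x)$ and $\sum_xN_{i,x}$ is at most the completion time.

For~(\ref{e.spread}), observe that
$$
(a_{i,x}-b_{i,x,c}/r)_+\le\E\big[N_{i,x}\cdot\mathbf 1[\Delta(x,c)\le r]\big]~.
$$
If $r<1$ the right side vanishes. Otherwise $r$ is an integer, and all work on tasks $x$ with $\Delta(x,c)\le r$ takes place in $(F_c-r,F_c+r]$. Worker $i$ has at most $2r$ rounds there.
\end{proof}

From now on $T$ is the least power of two, at least $1$, for which $\mathrm{LP}(T)$ is feasible, and a feasible solution is fixed. Then $T<2\,\OPT$, and the upper bound on $\OPT$ in Section~\ref{s.def} shows that $T$ is found in polynomial time.

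\subsection{Pruning the assignment}

We would like each worker to have only $O(r)$ work within distance $r$ of any task. Constraint~(\ref{e.spread}) does not guarantee this, because work on a nearby task may have a large value of $b$. The next lemma provides a substitute that is sufficient. It charges every pair of tasks to one of its two members, and keeps all total charges small.

\begin{lemma}
\label{l.prune}
Let $\Lambda=1024(S+2+2\ln t)$. In polynomial time one can find numbers $\hat a_{i,x}\in\set{0,a_{i,x}}$ and, for each worker $i$, a relation $\preceq_i$ on the tasks, with the following properties.
\begin{itemize}
\item[(a)] For every task $x$, $\sum_ip_{i,x}\hat a_{i,x}\ge1/4$.
\item[(b)] For all tasks $x,y$, equal or not, $x\preceq_iy$ or $y\preceq_ix$.
\item[(c)] If $\hat a_{i,y}>0$, then $\sum_{x:\,x\preceq_iy}\hat a_{i,x}/\rho(x,y)\le\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
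For a task $y$ and $r>0$, define a probability distribution on tasks by
$$
\pi^r_y(c)=\frac{e^{-\rho(y,c)/r}}{Z_r(y)},\qquad Z_r(y)=\sum_ce^{-\rho(y,c)/r}~.
$$
By the triangle inequality, $\pi^r_y(c)\le e^2\pi^r_x(c)$ whenever $\rho(x,y)\le r$. By Jensen's inequality,
$$
\frac{Z_{2r}(y)}{Z_r(y)}=\sum_c\pi^r_y(c)\,e^{\rho(y,c)/(2r)}\ge\exp\Big(\sum_c\pi^r_y(c)\frac{\rho(y,c)}{2r}\Big)~.
$$
For $r\ge d_y$ we have $1/e\le Z_r(y)\le t$. Taking logarithms and telescoping yields
\begin{equation}
\label{e.telescope}
\sum_{r\in\cR,\ r\ge d_y}\ \sum_c\pi^r_y(c)\frac{\rho(y,c)}r\le2+2\ln t~.
\end{equation}

Give the pair $(i,y)$ the label
$$
\lambda_r(i,y)=r+\sum_c\pi^r_y(c)\,\frac{b_{i,y,c}}{a_{i,y}}
$$
at scale $r$, or the label $r$ if $a_{i,y}=0$. The {\em scale of a pair} $x,y$ is the $r\in\cR$ with $r/2<\rho(x,y)\le r$. It is at least $d_y$. Declare $x\preceq_iy$ if $\lambda_r(i,x)\le\lambda_r(i,y)$ at this scale. Then (b) holds.

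Fix $i$, $y$ and $r$, and write $\lambda=\lambda_r(i,y)$. Let $U$ be the set of tasks $x\preceq_iy$ with $a_{i,x}>0$ such that the pair $x,y$ has scale $r$. We claim that $\sum_{x\in U}a_{i,x}\le128\lambda$. Let $r'$ be the power of two in $[16\lambda,32\lambda)$. If $r'>2T$, the claim follows from~(\ref{e.work}). Otherwise $r'\in\cR$. Each $x\in U$ satisfies
$$
\sum_c\pi^r_y(c)\,b_{i,x,c}\le e^2\sum_c\pi^r_x(c)\,b_{i,x,c}\le8\lambda\,a_{i,x}\le\frac{r'}2\,a_{i,x}~.
$$
Constraint~(\ref{e.spread}) gives $\sum_{x\in U}(a_{i,x}-b_{i,x,c}/r')\le2r'$ for every $c$. Averaging over $c$ according to $\pi^r_y$ gives $\frac12\sum_{x\in U}a_{i,x}\le2r'$, which proves the claim.

Summing the claim over the scales, we get
$$
D(i,y):=\sum_{x:\,x\preceq_iy}\frac{a_{i,x}}{\rho(x,y)}\le256\sum_{r\in\cR,\ r\ge d_y}\frac{\lambda_r(i,y)}r~.
$$
By~(\ref{e.work}), (\ref{e.moment}) and~(\ref{e.telescope}),
$$
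\sum_ip_{i,y}a_{i,y}D(i,y)\le256(S+2+2\ln t)=\Lambda/4~.
$$
Set $\hat a_{i,y}=a_{i,y}$ if $D(i,y)\le\Lambda$, and $\hat a_{i,y}=0$ otherwise. Then (c) holds. By Markov's inequality the sum $\sum_ip_{i,y}a_{i,y}\ge1/2$ loses at most $1/4$, so (a) holds too.
\end{proof}

The estimates in this proof have constant slack (for instance $e^2<8$), so it suffices to compute the distributions and labels with polynomially many bits.

\subsection{Random delays}

Let $\dist$ be the metric that agrees with $\rho$ on distinct tasks and is zero on the diagonal. Let $B(x,r)$ denote its closed balls. We need a Lipschitz function whose value at a task stays unpredictable when its values at distant tasks are revealed.

\begin{lemma}
\label{l.delay}
Let $K=72(S+5\ln t)$. There is a random function $f:[t]\to[0,KT]$ with the following properties.
\begin{itemize}
\item[(a)] Always $|f(x)-f(y)|\le K\dist(x,y)$ for all $x,y$.
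\item[(b)] Let $r\in\cR$, and let $P$ be a set of tasks at distance at least $4r$ from a task $x$. Conditioned on the values of $f$ on $P$, the variable $f(x)$ has a density bounded by $2/r$.
\end{itemize}
The function can be sampled in polynomial time, to polynomially many bits of precision.
\end{lemma}

\begin{proof}
For $r\in\cR$, let $\gamma_r(x)$ be the least power of two that is at least
$$
1+\ln\frac{|B(x,5r)|}{|B(x,r/2)|}~.
$$
We build one {\em layer} for each pair $(r,\gamma)$ such that $X=\set{x:\gamma_r(x)=\gamma}$ is nonempty. Its {\em centers} form a maximal subset of $X$ with pairwise distances greater than $r$. Each center $c$ draws $\xi_c\in[0,\gamma]$ with density $e^{-u}/(1-e^{-\gamma})$. All draws, in all layers, are independent. Put
$$
\phi(y)=\Big(\max_c\big(\gamma\,(r-\dist(y,c))+r\,\xi_c\big)\Big)_+,\qquad \chi(y)=\Big(1-\frac{4\,\dist(y,X)}r\Big)_+~.
$$
The layer is the function $\chi\phi$, and $f$ is the sum of all layers. Note that $\phi(y)$ does not depend on centers at distance $2r$ or more from $y$.

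We verify (a). The function $\phi$ is $\gamma$-Lipschitz with values in $[0,2\gamma r]$. The function $\chi$ is $(4/r)$-Lipschitz with values in $[0,1]$. So the layer is $9\gamma$-Lipschitz. Suppose $\chi(y)>0$. Then some $x\in X$ is within distance $r/4$ of $y$, so $B(y,r/4)\subseteq B(x,r/2)$ and $B(x,5r)\subseteq B(y,8r)$. Hence
$$
\gamma\le2(1+g_r(y)),\qquad\text{where } g_r(y)=\ln\frac{|B(y,8r)|}{|B(y,r/4)|}~.
$$
The values of $\gamma$ are powers of two, and $\sum_rg_r(y)\le5\ln t$ by telescoping. So the sum of $\gamma$ over all layers with $\chi(y)>0$ is at most $4(S+5\ln t)=K/18$. Only layers with $\chi(x)>0$ or $\chi(y)>0$ contribute to $f(x)-f(y)$, and (a) follows. Since $r\le2T$, we also get $f(y)\le4T\cdot K/18\le KT$.

We verify (b). Consider the layer $(r,\gamma)$ with $\gamma=\gamma_r(x)$, and let $C$ be the set of its centers at distance less than $2r$ from $x$. The balls $B(c,r/2)$ for $c\in C$ are disjoint subsets of $B(x,5r/2)$. Each has size at least $e^{1-\gamma}|B(c,5r)|\ge e^{1-\gamma}|B(x,5r/2)|$. Thus $|C|\le e^{\gamma-1}\le e^\gamma-1$.

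Condition on all draws except those of $C$ in this layer. This determines $f$ on $P$. We have $\chi(x)=1$, and some center is within distance $r$ of $x$, so the maximum defining $\phi(x)$ is nonnegative. Therefore
$$
f(x)=\beta+r\max_{c\in C}(\xi_c+\beta_c)
$$
for constants $\beta$ and $\beta_c$. The density of $\xi_c$ at any point $u$ is at most $\Pr[\xi_c>u]+1/(e^\gamma-1)$. Fix $v$ and write $u_c=\Pr[\xi_c+\beta_c>v]$. The density of the maximum at $v$ is at most
$$
\sum_{c\in C}\Big(u_c+\frac1{e^\gamma-1}\Big)\prod_{c'\in C\setminus\set{c}}(1-u_{c'})\le1+\frac{|C|}{e^\gamma-1}\le2~,
$$
because $\sum_cu_c\prod_{c'\ne c}(1-u_{c'})$ is the probability that exactly one of the variables exceeds $v$. This proves (b).
\end{proof}

Let $H=\lceil4\ln(2t)\rceil$, and define the {\em delayed time} of $x$ as
$$
\tau_x=(K+H+3)\,m_x+f(x)~.
$$
By~(\ref{e.metric}), (\ref{e.arc}) and Lemma~\ref{l.delay}(a),
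\begin{equation}
\label{e.gap}
\tau_y-\tau_x\ge(H+3)\,\rho(x,y)\ge(H+3)\,d_x\qquad\text{for every arc }x\to y~.
\end{equation}

The policy will start on $x$ at about time $\tau_x$, and the chance that $x$ is still unexecuted will then decay exponentially. Accordingly, let $\kappa_x(u)=d_x^{-1}e^{-u/(4d_x)}$ for $u\ge0$, and $\kappa_x(u)=0$ for $u<0$. Then $\kappa_x\le1/d_x$ and $\int\kappa_x=4$. The following proposition bounds the resulting load on a worker.

\begin{proposition}
\label{p.moment}
For every worker $i$, real number $z$ and integer $k\ge1$,
$$
\E\Big[\Big(\sum_x\hat a_{i,x}\,\kappa_x(z-\tau_x)\Big)^k\Big]\le t\,(64k\Lambda)^{k-1}~.
$$
\end{proposition}

\begin{proof}
Write $Y_x=\kappa_x(z-\tau_x)$. Fix a sequence $x_1,\ldots,x_k$ of tasks. We remove its indices one at a time. Let $I\subseteq[k]$ be the set of remaining indices, with $|I|\ge2$. If two of them carry the same task, call them $u$ and $v$. Otherwise choose distinct $u,v\in I$ that minimize $\rho(x_u,x_v)$. In both cases Lemma~\ref{l.prune}(b) lets us name them so that $x_u\preceq_ix_v$. We claim that
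\begin{equation}
\label{e.remove}
\E\Big[\prod_{j\in I}Y_{x_j}\Big]\le\frac{64}{\rho(x_u,x_v)}\ \E\Big[\prod_{j\in I\setminus\set{u}}Y_{x_j}\Big]~.
\end{equation}
In the first case this holds because $Y_{x_u}\le1/d_{x_u}=1/\rho(x_u,x_v)$. In the second case take $r\in\cR$ with $\rho(x_u,x_v)/8<r\le\rho(x_u,x_v)/4$. All other remaining tasks are at distance at least $4r$ from $x_u$. By Lemma~\ref{l.delay}(b), the expectation of $Y_{x_u}$ given their delays is at most $(2/r)\int\kappa_{x_u}=8/r$. This proves~(\ref{e.remove}).

Remove $u$, call $v$ its parent, and repeat. The last index $o$ satisfies $\E[Y_{x_o}]\le1/d_{x_o}$. We obtain a tree on $[k]$ rooted at $o$, with parent map $u\mapsto u^*$, such that
$$
\E\Big[\prod_{j=1}^k\hat a_{i,x_j}Y_{x_j}\Big]\le\frac{\hat a_{i,x_o}}{d_{x_o}}\prod_{u\ne o}\frac{64\,\hat a_{i,x_u}\cdot\mathbf 1[x_u\preceq_ix_{u^*}]}{\rho(x_u,x_{u^*})}~.
$$
Now fix a rooted tree, and sum the right side over all sequences of tasks with $\hat a_{i,x_j}>0$, starting from the leaves. By Lemma~\ref{l.prune}(c), each index other than the root contributes a factor of at most $64\Lambda$. The root contributes at most $t$, since $\hat a_{i,x}\le d_x$. There are $k^{k-1}$ rooted trees on $[k]$, and the proposition follows.
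\end{proof}

\subsection{The policy}

The policy is shown in Figure~\ref{f.policy}. It runs in {\em passes}. A pass consists of {\em steps}, and a step consists of one or more rounds. The {\em window} of task $x$ is the set of $\lceil Hd_x\rceil$ consecutive steps that begins with step $z_x$. The analysis allows $z_x$ to be any integer in $[\tau_x,\tau_x+2]$, so $\tau_x$ need only be computed approximately. Since $m_x\le3T$, $f(x)\le KT$ and $d_x\le2T$, we can fix in advance a number $Z=O(T\log t)$ such that all windows always lie in $\set{0,\ldots,Z-1}$.

\begin{figure}[ht]
\small
\begin{tabbing}
{\tt00}~~\=\hspace{1.5em}\=\hspace{1.5em}\=\kill
{\tt01}\>find $T$, solve $\mathrm{LP}(T)$, and compute $\hat a$ by Lemma~\ref{l.prune}\\
{\tt02}\>while some task is unexecuted, run a pass:\\
{\tt03}\>\>draw a fresh $f$ by Lemma~\ref{l.delay}, and pick integers $z_x\in[\tau_x,\tau_x+2]$\\
{\tt04}\>\>for $z=0$ to $Z-1$, run a step:\\
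{\tt05}\>\>\>call $x$ active if it is unexecuted, $z$ is in its window, and it was eligible when step $z_x$ began\\
{\tt06}\>\>\>each active $x$ sends a request to each worker $i$ independently with probability $\hat a_{i,x}/d_x$\\
{\tt07}\>\>\>each worker serves its requests, one per round, idling if the task is already executed\\
{\tt08}\>\>\>the step ends when all requests have been served, and lasts at least one round
\end{tabbing}
\caption{A policy for an arbitrary instance of ROPAS.}
\label{f.policy}
\end{figure}

\begin{lemma}
\label{l.pass}
Whatever happened before a pass, it ends with all tasks executed with probability at least $1/2$, and its expected length is $O(T\log^2t\,\log(t+n))$ rounds.
\end{lemma}

\begin{proof}
For each triple $(i,x,z)$, toss in advance a coin that decides whether a request is sent and a coin that decides whether the attempt succeeds. Consider the {\em ideal pass} that uses the same coins but ignores dependencies and earlier passes. In it, every task is active from the start of its window until one of its requests succeeds or the window ends. In the real pass, a task either sends the same requests as in the ideal pass or sends none. So no real step is longer than the corresponding ideal step.

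Given the delays, different tasks behave independently in the ideal pass. By Lemma~\ref{l.prune}(a), an active task $x$ remains unexecuted through a step with probability
$$
\prod_i\Big(1-\frac{p_{i,x}\hat a_{i,x}}{d_x}\Big)\le e^{-1/(4d_x)}~.
$$
It remains unexecuted through its window with probability at most $e^{-H/4}\le1/(2t)$. Thus with probability at least $1/2$ every task succeeds in the ideal pass. For an arc $x\to y$, inequality~(\ref{e.gap}) and $d_x\ge1$ give $z_y-z_x\ge Hd_x+1$. So the window of $x$ ends before that of $y$ begins. By induction along a topological order, when every task succeeds in the ideal pass, every task has been executed by the end of its window in the real pass.

Now fix a step $z$, and let $R_i$ be the number of requests that worker $i$ receives in this step of the ideal pass. Given the delays, $R_i$ is a sum of independent indicators, and its mean $\mu_i$ satisfies
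$$
\mu_i\le\sum_{x:\,z_x\le z}\frac{\hat a_{i,x}}{d_x}\,e^{-(z-z_x)/(4d_x)}\le2\sum_x\hat a_{i,x}\,\kappa_x(z-\tau_x)~.
$$
A sum $R$ of independent indicators with mean $\mu$ obeys $\E[R\,g(R)]\le\mu\,\E[g(R+1)]$ for every nondecreasing $g$. Applying this repeatedly gives $\E[R^k]\le(\mu+k)^k$. By Proposition~\ref{p.moment} and Minkowski's inequality,
$$
\E[R_i^k]^{1/k}\le k+128\,t^{1/k}k\Lambda~.
$$
With $k=\lceil\log_2(nt)\rceil$ we obtain
$$
\E[\max_iR_i]\le\Big(\sum_i\E[R_i^k]\Big)^{1/k}\le2k+256k\Lambda=O(\log t\,\log(t+n))~.
$$
The step lasts at most $1+\max_iR_i$ rounds, and there are $Z=O(T\log t)$ steps.
\end{proof}

By the lemma, pass number $j$ takes place with probability at most $2^{1-j}$, and its expected length given that it takes place is $O(T\log^2t\,\log(t+n))$. Since $T<2\,\OPT$, we have proved our first main result.

\begin{theorem}
\label{t.alg}
The policy of Figure~\ref{f.policy} is a randomized polynomial time $O(\log^2t\,\log(t+n))$-approximation for ROPAS, for every dag and every number of workers.
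\end{theorem}

In a unit instance we have $\OPT\le t$, and we may delete useless workers so that $n\le t$. The policy can then be simulated to its end, which produces an ordinary schedule.

\begin{corollary}
\label{c.umps}
For unit-length UMPS with $t$ jobs, a schedule of expected makespan $O(\log^3t)\cdot\OPT$ can be found in expected polynomial time.
\end{corollary}

\section{Complexity of scheduling}
\label{s.hard}

This section shows that two of the three logarithmic factors are essentially unavoidable, already for unit instances. We index chains of tasks by the leaves of a tree of height about $s$. Dependencies force leaves with a low common ancestor to advance at nearly the same pace. In a positive instance, a coloring staggers the chains perfectly. In a negative instance, each level of the tree contributes a constant to the second moment of a worker's load, and this creates collisions of size $\Omega(s)$. A few more levels at the top gather $\Omega(s)$ such collisions on one worker.

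We use two published results.

\begin{theorem}[\cite{Pet94,FHKS02}]
\label{t.color}
There is a constant $\delta_0>0$ such that it is NP-hard to distinguish $5$-regular graphs that are $3$-colorable from $5$-regular graphs in which every $3$-coloring leaves at least a $\delta_0$ fraction of the edges monochromatic.
\end{theorem}

Call a regular undirected multigraph an {\em $\eta$-expander} if its normalized adjacency operator has norm at most $\eta$ on the functions of mean zero. Taking powers of explicit constant-degree expanders gives the following.

\begin{theorem}[see~\cite{HLW06,Alo21}]
\label{t.expander}
For every $m\ge1$ and $0<\eta\le1/2$, an $\eta$-expander on $m$ vertices with degree $(1/\eta)^{O(1)}$ can be constructed in time polynomial in $m$ and $1/\eta$.
\end{theorem}

The expander mixing lemma~\cite{HLW06} implies that two vertex sets with no edge between them have densities whose product is at most $\eta^2$.

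\subsection{An auxiliary problem}

Let $V$ be a set of {\em letters}, and let $\cE$ be a family of three-element subsets of $V$, called {\em triples}. Two distinct letters are {\em adjacent} if some triple contains both. A set of letters is {\em independent} if no two of its members are adjacent. The {\em weight} $w_b$ of a letter $b$ is the fraction of triples that contain it, so $\sum_bw_b=3$. The weight of a set is the sum of the weights of its members. Let $\delta=\delta_0/17$.

\medskip\noindent
{\bf Rainbow Triples (RT)}\\
{\it Instance:} Letters $V$ and triples $\cE$ such that every letter lies in at least one and at most six triples.\\
{\it Question:} Is the instance {\em positive}, meaning that some map $\mathrm{col}:V\to\set{0,1,2}$ is injective on every triple, or {\em negative}, meaning that every independent set has weight at most $1-\delta$?
\medskip

\begin{lemma}
\label{l.rt}
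It is NP-hard to distinguish positive from negative instances of RT.
\end{lemma}

\begin{proof}
Take a $5$-regular graph on $g$ vertices. Create letters $(u,\alpha)$ and $(uv,\alpha)$ for each vertex $u$, edge $uv$ and $\alpha\in\mathbb Z_3$. The triples are $\set{(u,0),(u,1),(u,2)}$ and $\set{(u,\alpha),(v,\alpha),(uv,\alpha)}$. There are $17g/2$ of them, and each letter lies in one or six.

Given a proper coloring $c$ of the graph, color $(u,\alpha)$ with $c(u)+\alpha$, and color $(uv,\alpha)$ with the color missing from its triple. So the instance is positive.

Suppose instead that every coloring leaves a $\delta_0$ fraction of the $5g/2$ edges monochromatic. The letters $(u,\alpha)$ of an independent set define a proper partial coloring of the graph. It must leave at least $\delta_0g/2$ vertices uncolored, and the set misses the triple of each such vertex. The weight of an independent set is the fraction of triples that it meets, so it is at most $1-\delta$.
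\end{proof}

We need two consequences of being negative. The first is a weighted form of the Motzkin--Straus inequality~\cite{MS65}. For a vector $y=(y_b)_{b\in V}$ let
$$
P(y)=\frac1{|\cE|}\sum_{e\in\cE}\ \sum_{b,b'\in e,\ b\ne b'}y_by_{b'}~,
$$
where the inner sum is over ordered pairs.

\begin{lemma}
\label{l.quadratic}
In a negative instance, every nonnegative vector $y$ satisfies
$$
\Big(\sum_bw_by_b\Big)^2\le(1-\delta)\sum_bw_by_b^2+6P(y)~.
$$
\end{lemma}

\begin{proof}
We may ignore the letters with $y_b=0$. Let $\nu_b$ be the sum of $y_{b'}$ over the letters $b'$ adjacent to $b$. Give each letter $b$ an independent exponential clock of rate $y_b$, and select $b$ if its clock rings before those of all adjacent letters. The selected set is independent, and it contains $b$ with probability $y_b/(y_b+\nu_b)$. Hence $\sum_bw_by_b/(y_b+\nu_b)\le1-\delta$. By the Cauchy--Schwarz inequality,
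$$
\Big(\sum_bw_by_b\Big)^2\le(1-\delta)\sum_bw_by_b(y_b+\nu_b)~.
$$
Finally, $w_b\le6/|\cE|$ gives $\sum_bw_by_b\nu_b\le6P(y)$.
\end{proof}

The second consequence concerns words. A {\em clique} is a set of words of equal length such that any two of them have adjacent letters at the first position where they differ. The weight of a word is the product of the weights of its letters, and $w(G)$ is the total weight of a set $G$ of words. Fix a constant $C\ge1$ with $3\cdot2^{-C}\le\delta/2$.

\begin{lemma}
\label{l.clique}
In a negative instance, if the largest clique in $G\subseteq V^L$ has $a$ words, then $w(G)\le a^C(1-\delta/2)^L$.
\end{lemma}

\begin{proof}
We use induction on $L$. For $L=0$ we have $w(G)=|G|=a\le1$. For $L\ge1$, let $a_b$ be the size of the largest clique among the words of $G$ that begin with $b$. Then $a_b\le a$, and $a_b+a_{b'}\le a$ when $b$ and $b'$ are adjacent. So the letters with $a_b>a/2$ form an independent set, and
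$$
\sum_bw_ba_b^C\le a^C\,(1-\delta+3\cdot2^{-C})\le a^C(1-\delta/2)~.
$$
By induction, $w(G)\le(1-\delta/2)^{L-1}\sum_bw_ba_b^C$, which completes the proof.
\end{proof}

\subsection{The reduction}

Take an instance of RT with $N=|V|$ letters, and an integer $s$ larger than a suitable absolute constant. Set
$$
W=s^2,\qquad\eta=\frac1{2W^2},\qquad\theta=\frac{\delta s}{384},\qquad J=\lfloor W/\theta\rfloor+1~.
$$
Let $L$ be the least positive integer with $J^C(1-\delta/2)^L<1/W^2$, and let $Q=3^{L+s}$. Note that $J=O(s)$ and $L=O(\log s)$. We take $s$ so large that $\theta\ge3$ and $2\eta^2\le\min\set{\delta/2,1/(2s)}$.

For a word $v$ and a set of words $M$, we write $vM$ for the set of words of $M$ with $v$ prepended. For $h=0,\ldots,s$ we define a list $\cM_h$, with repetitions allowed, of cliques in $V^h$ that have $3^h$ words each. We also fix an $\eta$-expander on the entries of each list. The list $\cM_0$ has one entry, which consists of the empty word. The list $\cM_h$ has one entry for each outcome of the following experiment:
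\begin{quote}
Pick a uniform triple $\set{b_1,b_2,b_3}$ and a uniform entry $M_0$ of $\cM_{h-1}$. Take three independent uniform edges of the expander at $M_0$, and let $M_1,M_2,M_3$ be their other ends. Output $b_1M_1\cup b_2M_2\cup b_3M_3$.
\end{quote}
Each of $M_1,M_2,M_3$ is uniform in $\cM_{h-1}$. By induction, every word of $V^h$ occurs in some entry of $\cM_h$.

A {\em bundle} is a set $v_1M_1\cup\dots\cup v_jM_j$, where $1\le j\le J$, the distinct words $v_1,\ldots,v_j$ form a clique in $V^L$, and $M_1,\ldots,M_j$ is a walk in the expander on $\cM_s$. Every bundle is a clique in $V^{L+s}$, and every word of $V^{L+s}$ lies in some bundle.

We now define the unit instance. For $x,y\in V^{L+s}$, let $h(x,y)$ be $L+s$ minus the length of their longest common prefix.
\begin{itemize}
\item There is a worker $(k,M)$ for each $k\in[Q]$ and each bundle $M$.
\item There is a task $(x,k,M)$ for each worker $(k,M)$ and each $x\in M$. Only this worker can execute it.
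\item There is an arc from $(x,k,M)$ to $(y,k',M')$ whenever $k'-k\ge3^{h(x,y)}$.
\end{itemize}
The index $k$ increases along arcs, so the graph is a dag. The tasks with given $x$ and $k$ form the {\em stage} $(x,k)$. Since $h(x,x)=0$, the stages of one word are executed strictly one after another.

The expanders have degree $s^{O(1)}$, so $|\cM_s|\le(Ns)^{O(s)}$. The number of bundles is at most $J\cdot N^{LJ}\cdot|\cM_s|\cdot s^{O(J)}$. Hence the instance has size $N^{O(s\log s)}$, and it can be built deterministically within the same time bound.

\begin{lemma}
\label{l.positive}
If the instance of RT is positive, then $\OPT<2Q$.
\end{lemma}

\begin{proof}
Let $o(x)\in\set{0,\ldots,Q-1}$ be the number whose base-three digits, most significant first, are the colors of the letters of $x$. Execute the task $(x,k,M)$ in round $k+o(x)$. Distinct words of a clique have adjacent letters in some position, so their offsets differ. Thus no worker has two tasks in one round. Moreover $|o(x)-o(y)|<3^{h(x,y)}$, so every arc is respected. The schedule ends by round $2Q-1$. After rounds without work are deleted, the executed set grows in every round, so the schedule is realized by a regimen.
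\end{proof}

\begin{proposition}
\label{p.negative}
If the instance of RT is negative, then every execution takes more than $WQ/2$ rounds.
\end{proposition}

\begin{proof}
Suppose that some execution takes at most $WQ/2$ rounds. Cut time into $\lceil Q/2\rceil$ {\em periods} of $W$ rounds. For $\omega=(j,k)\in[Q]\times[Q]$, let $U_\omega$ be the set of words $x$ such that the whole stage $(x,k)$ is executed in period $j$. Worker $(k,M)$ executes at most $W$ tasks in a period, so
\begin{equation}
\label{e.capacity}
|M\cap U_\omega|\le W\qquad\text{for every bundle $M$ and every $\omega$.}
\end{equation}
We will find a bundle that violates this bound.

\medskip\noindent{\em Step 1: counting.}
There are at most $Q/2$ boundaries between periods, and each one splits at most one stage of a given word. So every word belongs to at least $Q/2$ and at most $Q$ of the sets $U_\omega$.

Say that a word $v$ of length $L+s-h$ has {\em height} $h$. Let $\Omega_v$ be the set of $\omega$ such that $U_\omega$ contains a word with prefix $v$. Suppose $(j,k)$ and $(j',k')$ are in $\Omega_v$ and $k'\ge k+3^h$. Then the arcs force $j'\ge j$. Hence the members of $\Omega_v$ whose $k$ lies in a fixed residue class modulo $3^h$ form a chain in the product order on $[Q]\times[Q]$. Such a chain has fewer than $2Q$ members, so
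\begin{equation}
\label{e.support}
|\Omega_v|\le2\cdot3^hQ~.
\end{equation}

For $v$ of height $h\le s$, define the random variable $X_{v,\omega}=|vM\cap U_\omega|$, where $M$ is uniform in $\cM_h$. Let $\mu_{v,\omega}$ be its mean. It vanishes for $\omega\notin\Omega_v$. Since $M$ has $3^h$ words,
\begin{equation}
\label{e.first}
3^hQ/2\le\sum_\omega\mu_{v,\omega}\le3^hQ~.
\end{equation}
By~(\ref{e.support}), (\ref{e.first}) and the Cauchy--Schwarz inequality,
\begin{equation}
\label{e.square}
\sum_\omega\mu_{v,\omega}^2\ge3^hQ/8~.
\end{equation}

\medskip\noindent{\em Step 2: the second moment grows with the height.}
Fix $\omega$, and drop it from the notation for a moment. Let $v$ have height $h$ with $1\le h\le s$, and put $y_b=\mu_{vb}$. The definition of $\cM_h$ gives $\mu_v=\sum_bw_by_b$. Let $A$ be the normalized adjacency operator of the expander on $\cM_{h-1}$. For two distinct letters $b,b'$ of the chosen triple, the expected product of their contributions to $X_v$ is
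$$
\E[(AX_{vb})(AX_{vb'})]\ge y_by_{b'}-\frac{\eta^2}2\big(\E[X_{vb}^2]+\E[X_{vb'}^2]\big)~.
$$
Expanding the square of the sum of the three contributions, we get
$$
\E[X_v^2]\ge(1-2\eta^2)\sum_bw_b\E[X_{vb}^2]+P(y)~.
$$
Multiply this by $6$ and subtract the inequality of Lemma~\ref{l.quadratic}:
$$
6\E[X_v^2]-\mu_v^2\ge(1-2\eta^2)\sum_bw_b\big(6\E[X_{vb}^2]-\mu_{vb}^2\big)+(\delta-2\eta^2)\sum_bw_b\mu_{vb}^2~.
$$
Now sum over $\omega$. Define
$$
\Phi(v)=\frac1{3^hQ}\sum_\omega\big(6\E[X_{v,\omega}^2]-\mu_{v,\omega}^2\big)\ge0~.
$$
Using~(\ref{e.square}) at height $h-1$ and $2\eta^2\le\delta/2$, we obtain
$$
\Phi(v)\ge(1-2\eta^2)\sum_b\frac{w_b}3\,\Phi(vb)+\frac\delta{16}~.
$$
The numbers $w_b/3$ sum to one, and $(1-2\eta^2)^s\ge1/2$. By induction on the height, every $v$ of height $s$ has $\Phi(v)\ge\delta s/32$. Consequently
\begin{equation}
\label{e.second}
\sum_\omega\E[X_{v,\omega}^2]\ge\frac{\delta s}{192}\,3^sQ=2\theta\cdot3^sQ\qquad\text{for every }v\in V^L~.
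\end{equation}

\medskip\noindent{\em Step 3: collisions of size $\theta$ are frequent.}
Let $v\in V^L$. Each set $vM$ with $M\in\cM_s$ is a bundle, so $X_{v,\omega}\le W$ by~(\ref{e.capacity}). Therefore
$$
\E[X_{v,\omega}^2]\le\theta\,\mu_{v,\omega}+W^2\Pr[X_{v,\omega}\ge\theta]~.
$$
With~(\ref{e.first}), (\ref{e.second}) and $\theta\ge3$, this gives $\sum_\omega\Pr[X_{v,\omega}\ge\theta]\ge3\cdot3^sQ/W^2$. Call $v$ {\em good for} $\omega$ if $\Pr[X_{v,\omega}\ge\theta]\ge1/W^2$. By~(\ref{e.support}), the $\omega$ for which $v$ is not good contribute at most $2\cdot3^sQ/W^2$ to the sum. So $v$ is good for at least $3^sQ/W^2$ values of $\omega$.

\medskip\noindent{\em Step 4: gathering the collisions.}
Let $G_\omega\subseteq V^L$ be the set of words that are good for $\omega$. Since $w(V^L)=3^L$, Step 3 gives $\sum_\omega w(G_\omega)\ge Q^2/W^2$. There are $Q^2$ values of $\omega$, so we can fix one with $w(G_\omega)\ge1/W^2$. By Lemma~\ref{l.clique} and the choice of $L$, the set $G_\omega$ contains a clique $v_1,\ldots,v_J$.

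Let $B_j$ be the set of entries $M$ of $\cM_s$ with $|v_jM\cap U_\omega|\ge\theta$. Each $B_j$ has density at least $1/W^2=2\eta$. Put $B_1'=B_1$, and let $B_{j+1}'$ consist of the entries of $B_{j+1}$ that have a neighbor in $B_j'$. If $B_j'$ has density at least $\eta$, then by the mixing lemma the entries with no neighbor in $B_j'$ have density at most $\eta$. So $B_{j+1}'$ also has density at least $\eta$. Thus $B_J'$ is nonempty, and there is a walk $M_1,\ldots,M_J$ with $M_j\in B_j$ for all $j$. The bundle $v_1M_1\cup\dots\cup v_JM_J$ contains at least $J\theta>W$ words of $U_\omega$. This contradicts~(\ref{e.capacity}).
\end{proof}

\subsection{Scheduling is inapproximable within $(\log t)^{2-\varepsilon}$}

It remains to choose the height $s$.

\begin{theorem}
\label{t.hard}
Let $0<\varepsilon<1$. ROPAS has no deterministic polynomial time $(\log t)^{2-\varepsilon}$-approximation unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{(\log N)^{O(1)}})$. It has no randomized one unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{(\log N)^{O(1)}})$. Both statements hold even for unit instances.
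\end{theorem}

\begin{proof}
Given an instance of RT with $N$ letters, apply the reduction with $s=\lceil(\log N)^{2/\varepsilon}\rceil$. It takes quasi-polynomial time, and
$$
\log t=O(s\log s\log N)=O(s^{1+\varepsilon/2}\log s)~.
$$
Since $(1+\varepsilon/2)(2-\varepsilon)<2$, we have $(\log t)^{2-\varepsilon}\le W/12$ for all large $N$.

Simulate the approximation for $\lfloor WQ/2\rfloor$ rounds, and accept if it finishes. If the instance of RT is positive, then by Lemma~\ref{l.positive} the expected completion time is at most $WQ/6$. A deterministic policy then finishes with certainty, because a unit instance has no randomness of its own. A randomized policy finishes with probability at least $2/3$. If the instance is negative, then by Proposition~\ref{p.negative} no policy ever finishes in time. The theorem now follows from Lemma~\ref{l.rt}.
\end{proof}

For constant $s$ the reduction runs in polynomial time and has gap $s^2/4$. This recovers the NP-hardness of every constant factor, first proved in~\cite{GRT26}.

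\end{document}
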